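# Exotic root graded groups of rank two and simple non-uniform lattices on Euclidean buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the expected coordinatization theorems for root graded groups fail in rank two. The coordinate ring of an $A_2$-graded group need not be alternative, and can even be a free nonassociative ring. A $G_2$-graded group need not come from a cubic norm pair. Our examples act on Euclidean buildings. Over finite fields they give non-uniform lattices with property (T) on exotic buildings of all three types $\tilde A_2$, $\tilde C_2$, $\tilde G_2$. We prove a normal subgroup theorem for these lattices. In particular, for every prime power $q$ we obtain continuum many simple lattices on $\tilde A_2$-buildings of order $q$.

## 1. Introduction

Let $\Phi$ be a root system, and write $[g,h]=g^{-1}h^{-1}gh$. Following [Wi, DMW], a group is *$\Phi$-graded* if it is generated by non-trivial subgroups $U_\alpha$ ($\alpha\in\Phi$) such that:

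- $[U_\alpha,U_\beta]\le\langle U_{i\alpha+j\beta}: i,j\ge1\rangle$ for non-proportional $\alpha,\beta$;
- for each $\alpha$, some element of $U_{-\alpha}U_\alpha U_{-\alpha}$ (a *Weyl element*) conjugates every $U_\beta$ to $U_{s_\alpha\beta}$;
- $U_{-\alpha}\cap\langle U_\beta:\beta>0\rangle=1$ for every positive system and every $\alpha>0$.

### Root graded groups

In crystallographic rank at least three, the coordinate structures of these groups are completely known. Wiedemann [Wi] proved coordinatization theorems, extending work of Shi. Voronetsky [V] showed that the structures which occur form a variety, that is, a class defined by identities.

In rank two, the classification of Moufang polygons [TW] suggests alternative rings for $A_2$ and cubic norm structures for $G_2$.

Every $A_2$-graded group is *coordinatized* by a unital nonassociative ring $R$: there are isomorphisms $x_{ij}\colon(R,+)\to U_{ij}$ with $[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)$. Faulkner [F] showed that every alternative ring occurs. Alternativity has been proved under additional hypotheses, for instance in [MW]. Whether any other ring occurs has remained open; see the preface of [Wi].

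For $G_2$, De Medts and Wiedemann [DMW] construct a graded group from every cubic norm structure over a commutative ring. The converse is known in the division case [TW].

We show that both converses are false in general. Let $k$ be a field. A *deformation of $k[t]$* is a $k$-bilinear product $*$ on $k[t]$, with identity element $1$, such that
$$\deg(t^i*t^j-t^{i+j})<i+j\qquad\text{for all } i,j.$$

**Theorem A.**

1. Every deformation of $k[t]$ coordinatizes an $A_2$-graded group.
2. Every free unital nonassociative ring coordinatizes an $A_2$-graded group. Hence coordinate rings of $A_2$-graded groups satisfy no non-trivial common identity.
3. Not every unital nonassociative ring occurs. Hence the coordinate rings do not form a variety.

**Theorem B.** There are finitely generated $G_2$-graded groups that are not coordinatized by any cubic norm structure or cubic norm pair.

### Lattices

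A *lattice* on a locally finite building $X$ is a group $\Gamma\le\operatorname{Aut}X$ with finite stabilizers such that $\sum_c|\Gamma_c|^{-1}<\infty$, where $c$ runs over representatives of the chamber orbits. It is *non-uniform* if $\Gamma\backslash X$ is not compact. An irreducible Euclidean building is *exotic* if it is not the Bruhat–Tits building of an algebraic group over a local field. It has *order $q$* if each panel lies in $q+1$ chambers.

For cocompact lattices, the normal subgroup theorem was proved by Bader, Furman and Lécureux [BFL] in type $\tilde A_2$, and by Lécureux and Witzel [LW] in all two-dimensional types. Applied to the five examples of Titz Mite and Witzel [TMW], which have type $\tilde C_2$ and order 2 or 3, it gave the first simple lattices on irreducible Euclidean buildings. To my knowledge, no non-uniform lattice on an exotic building was known, and no $\tilde A_2$-lattice was known to fail residual finiteness.

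**Theorem C.** Let $q$ be a power of a prime $p$.

1. There are continuum many pairwise non-isomorphic simple groups that are non-uniform lattices on exotic $\tilde A_2$-buildings of order $q$.
2. If $p\ge7$, the same holds in type $\tilde C_2$.
3. If $p\ge7$ and $q\equiv1 \pmod 3$, there is a non-uniform lattice on an exotic $\tilde G_2$-building of order $q$ whose non-trivial normal subgroups all have finite index.

All these groups are root graded and have Kazhdan's property (T). In particular, they are finitely generated.

We do not claim that these buildings have cocompact automorphism groups. The conjecture that *cocompact* exotic lattices are virtually simple [BCL, LW] is not addressed here.

### Method and standard facts

Soulé [So] showed that a Chevalley group over $k[t]$ acts on its building with a sector as fundamental domain. We deform the resulting complex of groups. The links see only leading terms, so non-positive curvature survives the deformation and prevents collapse. We then show that the cusps form a generalized polygon, which gives an elementary proof of the normal subgroup theorem.

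Constructing buildings from amalgams goes back to Tits, Ronan and Kantor. Non-algebraic variants of Kac–Moody groups were constructed in other types by Rémy and Ronan [RR].

We use the following facts.

**(F1)** A non-positively curved simple complex of groups over a simply connected piecewise Euclidean complex with finitely many shapes is strictly developable. Its local groups embed in the direct limit, and its development is CAT(0) [BH, II.12.28]. In dimension two, the curvature condition says that the vertex links of the local developments have girth at least $2\pi$.

**(F2)** A simply connected typed triangle complex whose links are generalized polygons, as prescribed by a Euclidean Coxeter diagram, is a building [T].

**(F3)** The boundary $\partial X$ of such a building is a generalized polygon, with the angle metric. An apartment is determined by its boundary. For a vertex $\xi\in\partial X$, the rays towards $\xi$, taken up to sharing a subray, form a tree. Its ends correspond naturally to the edges of $\partial X$ at $\xi$ [We, Chapters 8 and 11].

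**(F4)** An automorphism of a thick generalized $m$-gon is trivial if it fixes a path of $m+1$ edges and all edges at two consecutive vertices of this path [TW, (3.2), (3.7)].

## 2. The construction

Let $\Phi$ be $A_2$, $B_2$ or $G_2$, viewed as a set of linear forms on a Euclidean plane $E$ with origin $o$. Put $(m,e)=(3,1),(4,2),(6,3)$ respectively. Let $W$ be the Weyl group, $\theta$ the highest root and $Q$ the closed dominant sector.

Put $e_\alpha=e$ for long roots and $e_\alpha=1$ for short roots. The lines $\alpha=n$, for $n\in e_\alpha\mathbb Z$, triangulate $E$ as a Coxeter complex of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. For $x\in E$ put
$$\Phi_x=\{\alpha\in\Phi:\alpha(x)\in e_\alpha\mathbb Z\}.$$

Let $G_0$ be the adjoint Chevalley group of type $\Phi$ over $k$, generated by its root groups $U_\alpha^0$. Let $T\le N_0$ be its diagonal and monomial subgroups. For a simple root $\delta$, put $L_\delta=\langle T,U^0_{\delta},U^0_{-\delta}\rangle$ and choose a lift $n_\delta\in L_\delta\cap N_0$ of $s_\delta$.

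A *sector datum* is a group $U$ with the structure (D1)–(D3) below.

**(D1)** $U$ has subgroups $U_\alpha$ ($\alpha>0$) whose product map, in the circular order of the roots, is a bijection onto $U$. Each $U_\alpha$ is the union of a chain
$$U_\alpha^0\le U_\alpha^{e_\alpha}\le U_\alpha^{2e_\alpha}\le\cdots,$$
and $\prod_{\alpha>0} U^0_\alpha$ is the same group in $U$ as in $G_0$. For real $r$, let $U_\alpha^r$ be the last term with index at most $r$; it is trivial if $r<0$. We require, for all positive roots $\alpha,\beta$,
$$[U_\alpha^r,U_\beta^{r'}]\le\langle U_{i\alpha+j\beta}^{ir+jr'}:i,j\ge1\rangle .$$

In particular $U$ is nilpotent. For $\delta$ simple, $V_\delta=\prod_{0<\alpha\ne\delta}U_\alpha$ is a normal subgroup of $U$.

**(D2)** $T$ acts on $U$ and normalizes every $U_\alpha^r$. Each $L_\delta$ acts on $V_\delta$. These actions extend conjugation in $G_0$. The subgroup $TU_\delta^0\le L_\delta$ acts on $V_\delta$ as it does in $B:=T\ltimes U$, and $n_\delta$ maps $U_\alpha^r$ onto $U^r_{s_\delta\alpha}$.

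For $x\in Q$ put $U_x=\prod_{\alpha>0}U_\alpha^{\alpha(x)}$, and define
$$
\Gamma_x=\begin{cases}T\ltimes U_x& \text{if } x\text{ is interior to }Q,\\ L_\delta\ltimes(V_\delta\cap U_x)&\text{if }\delta(x)=0,\ x\ne o,\\ G_0&\text{if }x=o.\end{cases}
$$
In the second case, $V_\delta\cap U_x$ is invariant under $T$, $U_\delta^0$ and $n_\delta$, which generate $L_\delta$.

**(D3)** For each vertex $x\neq o$ of $Q$ there are a split reductive $k$-group $H_x$ with root system $\Phi_x$ and a homomorphism $\rho_x\colon\Gamma_x\to H_x(k)$ that maps $T$ into the split maximal torus. For each root $\alpha$ with $\alpha(x)\ge0$:

- if $\alpha\in\Phi_x$, then $\rho_x$ maps $U_\alpha^{\alpha(x)}$ onto the $\alpha$-root group of $H_x(k)$, with kernel $U_\alpha^{\alpha(x)-e_\alpha}$;
- if $\alpha\notin\Phi_x$, then $\rho_x$ is trivial on $U_\alpha^{\alpha(x)}$.

The group $\Gamma_x$ depends only on the open cell containing $x$, and there are compatible inclusions $\Gamma_y\le\Gamma_x$ for $y$ near $x$. So we have a simple complex of groups over $Q$. Let $\Gamma$ be its direct limit, and let
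$$X=(\Gamma\times Q)/\!\sim,\qquad (g,x)\sim(gh,x)\ \text{ for } h\in\Gamma_x .$$

**Proposition 2.1.** The groups $\Gamma_x$ embed in $\Gamma$, and $X$ is a Euclidean building of order $|k|$.

*Proof.* We determine the link of the local development at a vertex $x$. For $x=o$ it is the spherical building of $G_0$.

Let $x\ne o$. Identify the circle of directions at $x$ with the standard apartment of the spherical building $\Delta_x$ of $H_x$. Let $S_x$ be the set of directions pointing into $Q$. Let $P$ be the parabolic subgroup of $H_x(k)$ whose roots are the $\alpha\in\Phi_x$ with $\alpha(x)\ge0$.

By the Bruhat decomposition, $S_x$ is a strict fundamental domain for $P$ on $\Delta_x$. By (D3), $P$ is the product of $\rho_x(\Gamma_x)$ and the torus, which fixes $S_x$. So $S_x$ is also a strict fundamental domain for $\Gamma_x$.

We claim that the stabilizer of $v\in S_x$ in $\Gamma_x$ is $\Gamma_{x+\varepsilon v}$, for small $\varepsilon>0$. An element $\prod u_\alpha\in U_x$ fixes $v$ exactly when $\rho_x(u_\alpha)=1$ for all $\alpha\in\Phi_x$ with $\alpha(v)<0$. By (D3), this means that it lies in $U_{x+\varepsilon v}$. This proves the claim for interior $x$.

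If $\delta(x)=0$, the stabilizer of $v$ in $P$ is the product of its stabilizers in the Levi factor and in the unipotent radical. The stabilizer in $L_\delta$ is $L_\delta$ if $\delta(v)=0$, and $TU_\delta^0$ if $\delta(v)>0$. The claim follows again.

Thus the link at $x$ is $\Delta_x$, a generalized polygon of girth $2\pi$ in which every vertex has valency $|k|+1$. Apply (F1) and (F2). ∎

For $g\in B$, the set of $x\in Q$ with $g\in TU_x$ is a convex subcomplex containing a subsector. So the image of $g$ in $\Gamma$ does not depend on $x$, and $B$ embeds in $\Gamma$. Every element of $B$ fixes a subsector of $Q$. Likewise $L_\delta\ltimes V_\delta$ embeds in $\Gamma$, and $\Gamma=\langle G_0,U\rangle$.

**Proposition 2.2.** The groups $U_\alpha$ ($\alpha>0$) extend to a $\Phi$-grading of $\Gamma$ whose root groups are permuted by $N_0$.

*Proof.* Let $\beta$ be a dominant root. Its stabilizer in $W$ is generated by simple reflections, whose lifts normalize $U_\beta^r$ by (D2). So we may define $U_{w\beta}^r=nU_\beta^rn^{-1}$, where $n\in N_0$ lifts $w$. This agrees with the given groups, because each positive root is joined to a dominant one by simple reflections through positive roots.

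Any two non-proportional roots lie in a common positive system, so the commutator relations follow from (D1). The Weyl elements of $G_0$ are Weyl elements of $\Gamma$. The root groups generate $\Gamma$. It remains to prove $U\cap U_{-\alpha}=1$ for $\alpha>0$.

The natural map from $E$ onto $A:=N_0Q\subset X$ preserves types and sends adjacent triangles to distinct triangles. Hence $A$ is an apartment, which we identify with $E$. By construction, $U_\beta^r$ fixes the half-plane $\{\beta>r\}$ of $A$.

An element $u\in U\cap U_{-\alpha}$ therefore fixes a half-plane $\{\alpha<-r\}$ and a subsector of $Q$. By convexity it fixes $A$. Since it fixes the triangle of $Q$ at $o$, it lies in $\prod_{\beta>0}U_\beta^0$. It also fixes the standard apartment of the building of $G_0$. So $u=1$. ∎

## 3. The polygon of cusps

For each simple root $\delta$ put $P_\delta=\langle B,L_\delta\rangle$. Then $V_\delta\trianglelefteq P_\delta$. Let $\Pi$ be the coset graph with edge set $\Gamma/B$ and vertex set $\bigsqcup_\delta\Gamma/P_\delta$. Give its edges length $\pi/m$.

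The group $B$ fixes the edge $Q^\infty$ of $\partial X$ determined by $Q$. The group $L_\delta$ fixes the endpoint of the wall $\{\delta=0\}$ of $Q$. So there is an equivariant map $\iota\colon\Pi\to\partial X$ that is isometric on edges.

**Proposition 3.1.** The map $\iota$ is injective, $\Pi$ is a thick generalized $m$-gon, and $\Gamma$ acts faithfully on $\Pi$.

*Proof.* The Euclidean cone $C$ over $\Pi$ is a quotient of $\Gamma\times Q$, in which the stabilizer of $x\in Q$ is $B$, $P_\delta$ or $\Gamma$. This stabilizer contains $\Gamma_x$. So there is a natural map $\Psi\colon X\to C$. It does not increase distances on triangles, and is therefore 1-Lipschitz.

Represent points $\zeta,\zeta'\in\Pi$ by pairs $(g,v)$ and $(g',v')$, where $v,v'\in Q$ are unit vectors. For $r>0$,
$$
d_X\big(g(rv),g'(rv')\big)\ \ge\ d_C(r\zeta,r\zeta')=2r\sin\frac{\min(\pi,d_\Pi(\zeta,\zeta'))}{2}.
$$
Divide by $r$ and let $r\to\infty$. The left side tends to $2\sin\big(\angle(\iota\zeta,\iota\zeta')/2\big)$, by [BH, II.9.8]. Since $\iota$ is also 1-Lipschitz, we obtain
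$$\angle(\iota\zeta,\iota\zeta')=\min\big(\pi,d_\Pi(\zeta,\zeta')\big).$$

Hence $\Pi$ is a subgraph of $\partial X$, and its girth is at least $2m$. Two of its vertices at combinatorial distance less than $m$ in $\partial X$ have the same distance in $\Pi$. If they are at distance $m$ in $\partial X$, replace one by a neighbour in $\Pi$ to see that their distance in $\Pi$ is also $m$. Finally, $\Pi$ is edge-transitive and contains the building $G_0Q^\infty$ of $G_0$. So it is a thick generalized $m$-gon.

An element acting trivially on $\Pi$ stabilizes every apartment $gA$ with $g\in G_0$. These apartments intersect in $\{o\}$: their intersection is convex, and they have no common direction at $o$. So the element lies in $G_0$, which acts faithfully on its building. ∎

We now regard $\Pi$ as a subgraph of $\partial X$. It contains the circuit $\partial A$.

**Lemma 3.2.** If $\xi$ is a vertex of $\partial A$ with $\alpha(\xi)>0$, then $U_\alpha$ fixes every edge of $\partial X$ at $\xi$. In other words, $U_\alpha$ consists of root elations.

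*Proof.* After conjugating by $N_0$, we may assume that $\xi$ is the vertex of $Q^\infty$ with stabilizer $P_\delta$. Then $U_\alpha\le V_\delta$. Let $v\in Q$ be the unit vector towards $\xi$.

Any ray towards $\xi$ stays at bounded distance from the ray $r\mapsto rv$. Since $\Psi$ is 1-Lipschitz, its image under $\Psi$ eventually lies in the cone over the open star of $\xi$. So the ray contains a point $px$ with $p\in P_\delta$ and $x\in Q$. From there on it is the ray $r\mapsto p(x+rv)$.

For $u\in V_\delta$, the element $p^{-1}up\in V_\delta$ fixes $x+rv$ for all large $r$. So $u$ fixes a subray of every ray towards $\xi$. Apply (F3). ∎

## 4. Normal subgroups

Let $\zeta\in\partial A$ be the direction on which $\theta$ is maximal. It is the midpoint of $Q^\infty$ if $m=3$, and a vertex of $Q^\infty$ otherwise.

**Lemma 4.1.** The group $U_\theta$ fixes the closed ball of radius $\pi/2$ about $\zeta$ in $\Pi$. The centralizer of any non-trivial $u\in U_\theta$ fixes $\zeta$.

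*Proof.* For $m=3$, the first statement is Lemma 3.2. Otherwise, let $P_\delta$ be the stabilizer of $\zeta$, and let $\delta'$ be the other simple root. Since $s_\delta\theta=\theta$, we have $U_\theta\trianglelefteq P_\delta$.

If $m=4$, the edges of the ball are the $gQ^\infty$ with $g\in P_\delta P_{\delta'}$. For such $g$ we have $g^{-1}U_\theta g\le V_{\delta'}\le B$.

If $m=6$, the edges are the $gQ^\infty$ with $g\in P_\delta P_{\delta'}P_\delta$. The group $U_\theta U_{s_{\delta'}\theta}$ is normal in $P_{\delta'}$ and is contained in $V_\delta$. So $g^{-1}U_\theta g\le V_\delta\le B$. This proves the first statement.

Suppose that $g$ commutes with $u$ and $g\zeta\ne\zeta$. Then $u$ fixes the balls of radius $\pi/2$ about both points. Extend a geodesic from $\zeta$ to $g\zeta$ by $\pi/2$ at each end. This gives a path of at least $m+1$ edges fixed by $u$. Moreover, $u$ fixes all edges at both ends of any edge containing $\zeta$. So $u=1$ by (F4). ∎

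**Theorem 4.2.** Every non-trivial normal subgroup of $\Gamma$ meets the centre of $U$ non-trivially.

*Proof.* Since $U$ is nilpotent, it suffices to show that a normal subgroup $N$ with $N\cap U=1$ is trivial.

*Step 1: $N$ acts freely on the vertices of $\Pi$.* Let $g\in N\cap P_\delta$. Then $[g,V_\delta]\le N\cap V_\delta=1$.

Let $\xi_1,\dots,\xi_{m-1}$ be consecutive vertices of $\partial A$, where $\xi_1$ has stabilizer $P_\delta$ and $\xi_1\xi_2=Q^\infty$. They are the vertices on which a certain root $\alpha$ is positive, and $U_\alpha\le V_\delta$. Take $1\ne u\in U_\alpha$. By Lemma 3.2, $u$ fixes all edges at each $\xi_i$. Since $u$ commutes with $g$, it also fixes all edges at $g\xi_2$.

If $g\xi_2\neq\xi_2$, then $u$ fixes all edges at the $m$ consecutive vertices $g\xi_2,\xi_1,\dots,\xi_{m-1}$. This contradicts (F4). Hence $g\in B$.

Thus $N\cap P_\delta=N\cap B$ for both simple roots. This subgroup is normalized by both groups $P_\delta$, so it is normal in $\Gamma$. It fixes an edge of $\Pi$, hence every edge, and is therefore trivial.

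*Step 2: $N=1$.* Let $g\in N$, and let $\xi$ be a vertex of $\partial A$ with $\theta(\xi)=0$. Extend a geodesic from $\xi$ to $g\xi$ to a path of length $\pi$ in $\Pi$ starting at $\xi$. Its midpoint has the same type as $\zeta$, so it equals $h\zeta$ for some $h\in\Gamma$.

Take $1\ne u\in hU_\theta h^{-1}$. By Lemma 4.1, $u$ fixes $\xi$ and $g\xi$. So $[g,u]\in N$ fixes $\xi$, and $[g,u]=1$ by Step 1. By Lemma 4.1 again, $g$ fixes $h\zeta$. Since $g$ preserves types, it fixes a vertex, and $g=1$ by Step 1. ∎

## 5. Finite fields

In this section $k=\mathbb F_q$, and we assume $q\ge7$ if $\Phi\ne A_2$.

**Proposition 5.1.** $\Gamma$ is a non-uniform lattice on $X$ and has property (T).

*Proof.* By (D3), each step in the filtration of $U_\alpha$ has index $q$. So $\Gamma_x$ is finite, and $|\Gamma_x|\ge q^{\theta(x)/e}$. There are $O(r^2)$ triangles in $Q\cap\{\theta\le r\}$. Hence $\sum_{c\subset Q}|\Gamma_c|^{-1}<\infty$. The action is faithful, and its quotient $Q$ is not compact.

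For (T) we use Garland's method, in a form close to [DJ]. Let $H$ be a unitary representation without non-zero invariant vectors. Let $\mathcal H$ be the Hilbert space of equivariant maps $F$ from the triangles of $X$ to $H$ with
$$\|F\|^2=\sum_{c\subset Q}\frac{|F(c)|^2}{|\Gamma_c|}=\sum_x\frac1{|\Gamma_x|}\sum_{c\ni x}|F(c)|^2<\infty .$$
In the second expression, $x$ runs over the vertices of $Q$ of any one type, and $c$ over all triangles of $X$ containing $x$.

For each type $i$ of edge, let $1-A_i$ be the operator that averages over the triangles sharing an edge of type $i$. Each $A_i$ is an orthogonal projection.

On the link of a vertex, which is a generalized $m_{ij}$-gon, the operator $2-A_i-A_j$ has the same non-zero eigenvalues as $1+\mathrm{Adj}/(q+1)$. Here $\mathrm{Adj}$ is the adjacency matrix of the link. Its second largest eigenvalue is $2\sqrt q\cos(\pi/m_{ij})$ [FH]. So the non-zero spectrum of $A_i+A_j$ is bounded below by $1-\lambda_{ij}$, where
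$$\lambda_{ij}=\frac{2\sqrt q}{q+1}\cos\frac{\pi}{m_{ij}}.$$
Equivalently, $A_iA_j+A_jA_i\ge-\lambda_{ij}(A_i+A_j)$. By the second formula for the norm, this inequality holds on $\mathcal H$.

Our assumption on $q$ gives $\sum_{j\ne i}\lambda_{ij}\le1-\varepsilon$ for all $i$ and some $\varepsilon>0$. So $D=\sum A_i$ satisfies $D^2\ge\varepsilon D$. Elements of $\ker D$ are constant maps with invariant value, so $\ker D=0$. Therefore $D\ge\varepsilon$.

Suppose that $(v_n)$ is a sequence of almost invariant unit vectors. For $c\subset Q$ let $F_n(c)$ be the $\Gamma_c$-average of $v_n$, and extend $F_n$ equivariantly. Then $|F_n|\le1$, and $F_n(c)-v_n\to0$ for every triangle $c$ of $X$. By dominated convergence, $\|DF_n\|\to0$, while $\|F_n\|^2\to\sum_{c\subset Q}|\Gamma_c|^{-1}>0$. This contradicts $D\ge\varepsilon$. ∎

**Lemma 5.2.** Let $N\trianglelefteq\Gamma$. If every $U_\alpha$ has finite image in $\Gamma/N$, then $\Gamma/N$ is finite.

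*Proof.* Put $M_\delta=\langle T,U_\delta,U_{-\delta}\rangle$ and $V_\delta^-=\langle U_{-\alpha}:0<\alpha\ne\delta\rangle$. The group $M_\delta$ normalizes $V_\delta$ and $V_\delta^-$. So these two groups generate a normal subgroup of $\Gamma$. It contains a conjugate of each root group, and hence equals $\Gamma$.

Both $V_\delta$ and $V_\delta^-$ have finite image in $\Gamma/N$. So a finite-index subgroup of $M_\delta$ maps into the centre $Z$ of $\Gamma/N$. Hence $P_\delta=M_\delta V_\delta$ has finite image in $(\Gamma/N)/Z$.

Since $\Pi$ has finite diameter, $\Gamma$ is a product of finitely many copies of the two groups $P_\delta$. So $\Gamma/N$ is virtually abelian. It has property (T), and is therefore finite. ∎

**Lemma 5.3.** If $\Gamma$ is simple, then $X$ is exotic.

*Proof.* Suppose that $X$ is the building of an adjoint simple group $\mathbf H$ over a local field $K$. The root elations of $\partial X$ lie in $\mathbf H(K)$. By Proposition 3.1 and Lemma 3.2, $\Gamma$ is then linear. It is finitely generated by (T), so it is residually finite by Malcev's theorem. An infinite simple group is not residually finite. ∎

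## 6. Type $A_2$

Let $R=(k[t],*)$ be a deformation of $k[t]$, and let $G_0=\mathrm{PSL}_3(k)$. Let $U$ be the set of upper unitriangular $3\times3$ matrices over $R$. It is a group, because checking associativity involves no product of three off-diagonal entries. Filter its root groups by degree.

The groups $T$ and $L_\delta$ act by matrix conjugation, which uses only the $k$-vector space structure of $R$. Conditions (D1) and (D2) are immediate.

For a vertex $x$, let $H_x=\mathrm{PGL}_3$. Let $\rho_x$ be the inclusion on $T$ or $L_\delta$. On $U_x$, let it replace the entry in position $\alpha$ by its coefficient of $t^{\alpha(x)}$. Leading terms multiply in $R$ as they do in $k[t]$, so $\rho_x$ is a homomorphism and (D3) holds.

Write $\Gamma(R)$ for the resulting group. Conjugation by $N_0$ extends $x_{12},x_{13},x_{23}$ to isomorphisms $x_{ij}\colon (R,+)\to U_{ij}$ for all $i\ne j$, on which monomial matrices act by the usual formulas. By bilinearity,
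$$[x_{ij}(a),x_{jl}(b)]=x_{il}(a*b).\tag{1}$$

### Proof of Theorem A

Part 1 is Proposition 2.2 together with (1).

For part 2, let $f\neq0$ be an element of a free unital nonassociative $k$-algebra. Let $w_0,\dots,w_{M-1}$ be the non-empty monomials of degree at most $\deg f$ in the variables of $f$. Put $\hat w_i=t^{M+i}$. Define
$$\hat v*\hat w=\hat v\hat w+\widehat{vw}\qquad\text{whenever }\deg(vw)\le\deg f,$$
and leave all other products of powers of $t$ unchanged.

This is a deformation, because $\deg\widehat{vw}<2M\le\deg(\hat v\hat w)$. The subspace $t^{2M}k[t]$ is an ideal. Substitute $\hat z$ for each variable $z$ of $f$, and $0$ for the other variables. Modulo this ideal, each $w_i$ evaluates to $\hat w_i$. So $f$ does not evaluate to zero.

Thus the free algebra embeds in a product $\prod_f R_f$ of deformations. Taking $k=\mathbb Q$, the same holds for the free ring.

For any unital subring $S$ of $\prod_f R_f$, the elements $x_{ij}(a)$ with $a\in S$ generate an $A_2$-graded subgroup of $\prod_f\Gamma(R_f)$. Indeed, the commutator relations and non-degeneracy hold coordinatewise. The elements $x_{ji}(-1)x_{ij}(1)x_{ji}(-1)$ permute the root elements up to signs that do not depend on $f$, so they are Weyl elements. This subgroup is coordinatized by $S$.

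For part 3, let $S$ coordinatize any $A_2$-graded group. Suppose that $a\in S$ satisfies $a(ab)=b=(ba)a$ for all $b$. By the commutator relations, conjugation by $x_{12}(a)x_{21}(-a)x_{12}(a)$ sends
$$x_{23}(b)\mapsto x_{13}(ab),\qquad x_{31}(b')\mapsto x_{32}(-b'a).$$
It therefore sends their commutator $x_{21}(bb')$ to $x_{12}(-(ab)(b'a))$. Comparing with the pair $(bb',1)$ gives the Moufang-type condition
$$(ab)(b'a)=(a(bb'))a.$$

Now take the $\mathbb Q$-algebra with basis $1,a,b,c$ and products
$$a^2=1,\quad ab=ba=b,\quad ac=c=-ca,\quad b^2=c,\quad bc=cb=c^2=0.$$
The element $a$ satisfies the hypothesis, but $(ab)(ba)=c$ and $(a(bb))a=-c$. So this ring does not occur, although it is a quotient of a free ring. ∎

### Proof of Theorem C(1)

Let $k=\mathbb F_q$, and let $1\ne N\trianglelefteq\Gamma(R)$. The set $I=\{a:x_{ij}(a)\in N\}$ does not depend on $(i,j)$, and it is a two-sided ideal by (1). The centre of $U$ is $U_{13}$, so $I\ne0$ by Theorem 4.2. Hence **$\Gamma(R)$ is simple whenever $R$ is simple.**

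(For arbitrary $R$, a non-zero ideal contains elements of every large degree and so has finite index. Lemma 5.2 then shows that $N$ has finite index.)

For any family $c=(c_{ij})_{i,j\ge2}$ in $k$, define a deformation $R_c$ by
$$t*t^j=t^{j+1}\ \ (j\ge1),\qquad t^i*t=t^{i+1}+t^{i-2}\ \ (i\ge2),\qquad t^i*t^j=t^{i+j}+c_{ij}\ \ (i,j\ge2).$$
If $\deg f=n\ge2$, then $f*t-t*f$ has degree $n-2$. If $\deg f=1$, then $t^2*f-f*t^2$ is a non-zero constant. So every non-zero ideal contains $1$, and $R_c$ is simple. It is not alternative, since $(t*t)*t-t*(t*t)=1$.

By Proposition 5.1 and Lemma 5.3, $\Gamma(R_c)$ is a simple non-uniform lattice with (T) on an exotic building.

It remains to count isomorphism classes. Consider the finite tuple consisting of the elements of $G_0$ and the six elements $x_{ij}(t)$. By (1), each $x_{ij}(t^n)$ is a word in this tuple that does not depend on $c$. The relations
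$$[x_{12}(t^i),x_{23}(t^j)]=x_{13}(t^{i+j})\,x_{13}(c_{ij})$$
then show that the group together with this tuple determines $c$. A countable group has only countably many finite tuples. So each isomorphism class contains $\Gamma(R_c)$ for only countably many $c$, and there are continuum many classes. ∎

## 7. Types $B_2$ and $G_2$

Assume that $k$ has characteristic $0$ or at least $7$, and contains a primitive $e$-th root of unity. Let $\gamma$ be the long simple root and $\eta$ the short simple root.

### 7.1 Twisted current algebras

Let $\mathbf G$ be the split adjoint group of type $D_3$ if $e=2$, and of type $D_4$ if $e=3$. A pinned automorphism $\sigma$ of order $e$ grades its Lie algebra as $\mathfrak g=\bigoplus_{j\in\mathbb Z/e}\mathfrak g_j$.

The algebra $\mathfrak g_0$ is simple of type $\Phi$. For $j\ne0$, the weights of $\mathfrak g_j$ are $0$ and the short roots, each with multiplicity one (see [K, §8.3]). So, for $\alpha\in\Phi$, the weight space $\mathfrak g_{j,\alpha}$ is a line if $e_\alpha\mid j$, and is zero otherwise. The group $G_0\le\mathbf G(k)$ preserves each $\mathfrak g_j$.

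At a vertex $x\in E$, all $\alpha(x)$ are integers if $e=2$, and lie in $\frac12\mathbb Z$ if $e=3$. Let $\omega$ be a primitive $2e$-th root of unity. Multiplying $\mathfrak g_{j,\alpha}$ by $\omega^{2(j-\alpha(x))}$, for $\alpha\in\Phi\cup\{0\}$, defines a $k$-automorphism of $\mathbf G$. It is the product of $\sigma$ and a torus element, and its order divides $2e$.

The identity component $H_x$ of its fixed group is reductive [St], and has Lie algebra
$$\mathfrak h_x=\mathfrak g_{0,0}\oplus\bigoplus_{\alpha\in\Phi_x}\mathfrak g_{\alpha(x),\alpha}.$$
So $H_x$ is split with root system $\Phi_x$.

If $\gamma(x)=0$ and $\eta(x)=j\in\mathbb Z$, then $\Phi_x=\Phi$. Root strings in $\mathfrak h_x$ then give
$$(\operatorname{ad}z)^iy\ne0\qquad\text{for }\ 0\ne z\in\mathfrak g_{j,\eta},\quad 0\ne y\in\mathfrak g_{0,\gamma},\quad i\le e.\tag{2}$$

Put
$$\mathcal A=\bigoplus_{n\ge0}\mathfrak g_n s^n,\qquad t=s^e.$$
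This is a $k[t]$-module with weight spaces $\mathcal A_\alpha$. We say that $\mathfrak g_ns^n$ has *degree* $n$ and *class* $n \bmod e$. Define a bracket on $\mathcal A$ by $\{ys^i,zs^j\}=[y,z]s^{i+j}$, with the following exceptions.

- **Type $B_2$.** Fix a linear form $c\colon tk[t]\to k$. For $i,j$ odd, put
$$\{ys^i,zs^j\}=[y,z]\big(s^{i+j}+c(s^{i+j})\big).$$
- **Type $G_2$.** Fix $\nu\in k$. For $i\equiv j\equiv2\pmod3$, put
$$\{ys^i,zs^j\}=[y,z]\big(s^{i+j}+\nu s^{i+j-3}\big).$$

The bracket is alternating and $G_0$-invariant. It differs from the usual one only by terms of lower degree. It need not satisfy the Jacobi identity on all of $\mathcal A$.

**Lemma 7.1.** $\mathcal A_+=\bigoplus_{\alpha>0}\mathcal A_\alpha$ is a Lie algebra with centre $\mathcal A_\theta$.

*Proof.* We check the Jacobi identity on three homogeneous weight vectors whose weights add up to a root.

In type $B_2$, the weights must be $\gamma,\eta,\eta$. Since $2\eta$ is not a weight, the identity reads $\{\{y,z\},z'\}=\{\{y,z'\},z\}$, where $y\in\mathcal A_\gamma$ has even degree. If $z$ and $z'$ both have odd degree, the two sides arise from their equal undeformed values by the same substitution $s^n\mapsto s^n+c(s^n)$. Otherwise neither side changes.

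In type $G_2$, each term of the Jacobi identity is its undeformed value times a power of $1+\nu/t$. For classes $(0,j,l)$, $(1,1,1)$ and $(2,2,2)$, this power is the same in all three terms.

For classes $(1,1,2)$ and $(1,2,2)$, the three weights are short and the total class is non-zero. So a non-zero term would have short weight. But a sum of three short positive roots has $\eta$-coefficient at least $3$, and is not a short root. Hence all terms vanish.

The centre is graded by weights and contains $\mathcal A_\theta$. Let $0\neq a\in\mathcal A_\alpha$ with $\alpha\ne\theta$. Choose $x$ with $\gamma(x)=0$, $\eta(x)\in\mathbb Z$ and $\alpha(x)\equiv\deg a\pmod e$. The leading coefficient of $a$ is a root vector of $\mathfrak h_x$ for a root that is not highest. So it fails to commute with some positive root vector of $\mathfrak h_x$. Comparing leading terms shows that $a$ is not central. ∎

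Since $\mathcal A_+$ has nilpotency class at most $5$, the Baker–Campbell–Hausdorff formula makes it a group $U=\exp\mathcal A_+$. Put $U_\alpha=\exp\mathcal A_\alpha$, filtered by degree. The centre of $U$ is $U_\theta$.

For the same reason, the exponential map identifies $\mathfrak g_+=\bigoplus_{j,\,\alpha>0}\mathfrak g_{j,\alpha}$, with its Baker–Campbell–Hausdorff product, with a maximal unipotent subgroup of $\mathbf G(k)$ [Se, §5]. Condition (D1) follows. Condition (D2) holds because $G_0$ acts on $\mathcal A$ by degree-preserving automorphisms.

For (D3), take the coefficient of $s^{\alpha(x)}$ in each component $\mathcal A_\alpha$. Since the deformation affects only lower terms, this is a Lie algebra homomorphism from $\log U_x$ to $\mathfrak h_x\cap\mathfrak g_+$. It gives a group homomorphism $U_x\to H_x(k)$ that commutes with $T$. If $\delta(x)=0$, its restriction to $V_\delta\cap U_x$ also commutes with $U^0_\delta$ and $n_\delta$, hence with $L_\delta$. This defines $\rho_x$.

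We obtain $\Phi$-graded groups $\Gamma_c$ in type $B_2$ and $\Gamma_\nu$ in type $G_2$. By $N_0$-invariance, the commutator relations in every positive system are given by the bracket of $\mathcal A$.

### 7.2 Normal subgroups and Theorem C(2)

Let $k=\mathbb F_q$. Fix Chevalley basis vectors $y_\alpha\in\mathfrak g_{0,\alpha}$ and non-zero vectors $z_j\in\mathfrak g_{j,\eta}$. For long $\alpha$ and $r\in k[t]$, write $x_\alpha(r)=\exp(y_\alpha r)$.

Let $1\ne N\trianglelefteq\Gamma$. The additive group $I=\{r:x_\alpha(r)\in N\}$ is the same for all long roots $\alpha$. It is non-zero by Theorem 4.2 and Lemma 7.1.

*The group $I$ is an ideal of $k[t]$.* In type $G_2$, this follows from the undeformed $A_2$-relations between the long root groups.

In type $B_2$, the group $U$ has class $3$, so triple commutators are given by triple brackets. By (2), there are constants $\kappa_0,\kappa_1\in k^\times$, independent of $c$, such that for all $r,b\in k[t]$,
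$$[[x_\gamma(r),\exp(z_0b)],\exp z_0]=x_\theta(\kappa_0rb),\tag{3}$$
$$[[x_\gamma(r),\exp(z_1sb)],\exp(z_1s)]=x_\theta\big(\kappa_1(trb+c(trb))\big).\tag{4}$$
By (3), $I$ is an ideal.

*The subgroup $N$ has finite index, and $N=\Gamma$ if $I=k[t]$.* Let $\beta$ be the highest short root. Let $U'$ be the product of the root groups of greater height. These roots are all long, so $U'$ has finite image in $\Gamma/N$.

For $0\ne r\in I$ and $a\in\mathcal A_\eta$, consider
$$[x_\gamma(r),\exp a]\ \ \text{in type }B_2,\qquad [[x_\gamma(r),\exp a],\exp z_0]\ \ \text{in type }G_2 .$$
These elements lie in $N$. Modulo $U'$, they equal $\exp(r\{y_\gamma,a\})$ and $\exp(r\{\{y_\gamma,a\},z_0\})$ respectively.

As $a$ varies, they exhaust $\exp(r\mathcal A_\beta)$. Indeed, each bracket here is the bijection from weight $-1$ to weight $1$ for an $\mathfrak{sl}_2$ in $\mathfrak g_0$. So $U_\beta$ has finite image in $\Gamma/N$, and trivial image if $I=k[t]$. All short root groups are conjugate, so the claim follows from Lemma 5.2.

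*Proof of Theorem C(2).* Choose $c$ that vanishes on no ideal $trk[t]$ with $r\ne0$. This excludes only countably many linear forms, since each such ideal has finite index. By (4), $I$ then contains a non-zero constant. So $\Gamma_c$ is simple. Proposition 5.1 and Lemma 5.3 apply.

Consider the finite tuple formed by the elements of $G_0$ and $U_\eta^2$. By (3) and conjugation by $N_0$, each $x_\alpha(t^n)$ with $\alpha$ long is a word in this tuple that does not depend on $c$. By (4), the group together with the tuple determines $c$. As in Section 6, there are continuum many isomorphism classes. ∎

### 7.3 Proof of Theorems B and C(3)

Number the roots of $G_2$ circularly, as in [DMW, TW]:
$$\alpha_1=\eta,\quad \alpha_2=\gamma+3\eta,\quad \alpha_3=\gamma+2\eta,\quad \alpha_4=2\gamma+3\eta,\quad \alpha_5=\gamma+\eta,\quad \alpha_6=\gamma,$$
and $\alpha_{i+6}=-\alpha_i$. Write $U_i=U_{\alpha_i}$. For $u\in U_i$ and $v\in U_{i+5}$, let $[u,v]_j$ be the $U_j$-factor of $[u,v]\in U_{i+1}\cdots U_{i+4}$.

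In a group coordinatized by a cubic norm pair $(J,J')$ with norm $\mathsf N$, as in [DMW, §7], we have
$$[x_1(a),x_6(\lambda)]=x_2(\pm\lambda\mathsf N(a))\,x_3(\pm\lambda a^\sharp)\,x_4(\pm\lambda^2\mathsf N(a))\,x_5(\pm\lambda a),$$
$$[x_2(\lambda),x_6(\mu)]=x_4(\pm\lambda\mu).$$
The same formulas hold with all indices increased by $2$ and with $J,J'$ interchanged. This is all that we use about coordinatizations, and the signs are irrelevant.

The adjoint identity $a^{\sharp\sharp}=\mathsf N(a)a$ then implies
$$\big[[u,v]_3,\,w\big]_5=\big[u,\,[[u,v]_4,w]\big]_5^{\pm1}\qquad(u\in U_1,\ v\in U_6,\ w\in U_8).\tag{5}$$
Indeed, for $u=x_1(a)$, $v=x_6(\lambda)$ and $w=x_8(\mu)$, both sides are $x_5(\pm\mu\lambda^2\mathsf N(a)a)$.

**Lemma 7.2.** Condition (5) holds in $\Gamma_\nu$ for at most one $\nu\in k$.

*Proof.* Modulo $U_4$, the group $U_2\cdots U_6$ is abelian, and for $a\in\mathcal A_\eta$ the element $\exp a$ acts on it by $\exp\operatorname{ad}a$. So for $y\in\mathcal A_\gamma$,
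$$[\exp a,\exp y]_5=\exp(\pm\{a,y\}),\qquad[\exp a,\exp y]_3=\exp(\pm\tfrac12\{a,\{a,y\}\}).$$
The corresponding formulas hold for the simple system $(\alpha_3,\alpha_8)$.

Take $a=z_0+z_1s$, $y=y_\gamma$ and $y'=y_{\alpha_8}$. The element
$$b=\tfrac12\{a,\{a,y\}\}=b_0+b_1s+b_2s^2$$
does not depend on $\nu$, and $b_2=\frac12[z_1,[z_1,y]]\ne0$ by (2). Put
$$d_\nu=\tfrac12\{b,\{b,y'\}\}=d_0+\tfrac\nu2\,[b_2,[b_2,y']]\,s .$$
Here $[b_2,[b_2,y']]\neq0$, by (2) for the simple system $(\alpha_3,\alpha_8)$.

Apply (5) to $u=\exp a$, $v=\exp y$ and $w=\exp y'$. Since $[[u,v]_4,w]\in U_6$, it gives
$$d_\nu\in\{a,\mathcal A_\gamma\}=k[t]\cdot\big([z_0,y]+[z_1,y]s\big).$$
Every non-zero element of this subspace has a non-zero component of class $0$. For $\nu\ne\nu'$, however, $d_\nu-d_{\nu'}$ is non-zero and has class $1$. So at most one $d_\nu$ lies in the subspace. ∎

Now let $k=\mathbb F_q$ with $p\ge7$ and $q\equiv1\pmod3$, and choose $\nu$ for which (5) fails. The group $\Gamma_\nu$ is $G_2$-graded by Proposition 2.2 and finitely generated by Proposition 5.1. It is not coordinatized by a cubic norm pair. This proves Theorem B.

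By Proposition 5.1 and Section 7.2, $\Gamma_\nu$ is a non-uniform lattice with (T) whose non-trivial normal subgroups have finite index. Suppose that its building $X$ is Bruhat–Tits. Then $\partial X$ is a Moufang hexagon. By Proposition 3.1 and Lemma 3.2, the groups $U_i$ embed in its root groups $\hat U_i$.

Every Moufang hexagon is coordinatized by a cubic norm structure $J$ over a field [TW, (16.8), (17.5), (32.12)]. Its root groups are parametrized alternately by $J$ and by the field, and those parametrized by the field satisfy $[\hat U_i,\hat U_{i+2}]=1$. Since $[U_1^0,U_3^0]\ne1$, the odd root groups are the ones parametrized by $J$. So (5) holds for the $\hat U_i$, and hence for the $U_i$. This contradiction shows that $X$ is exotic, and proves Theorem C(3). ∎
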